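\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem,microtype}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand*{\C}{\mathbb C}
\newcommand*{\N}{\mathbb N}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\Gr}{\mathcal G}
\newcommand*{\Hilm}{\mathcal E}
\newcommand*{\CP}{\mathcal O}
\newcommand*{\Tiles}{\mathcal T}
\newcommand*{\Free}{\mathcal T_{\mathrm{free}}}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\Contc}{\mathrm{C_c}}
\newcommand*{\Cst}{\mathrm C^*}
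\newcommand*{\Cred}{\mathrm C^*_{\mathrm r}}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Finite and infinite projections in Cuntz--Pimsner algebras]{Finite and infinite projections in simple Cuntz--Pimsner algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a simple Cuntz--Pimsner algebra over a commutative \(\Cst\)-algebra may be neither stably finite nor purely infinite. We construct, for any minimal, effective, ample groupoid without invariant measures, a minimal extension and a twist whose \(\Cst\)-algebra is finite, but not stably finite. This gives nuclear examples from one correspondence of rank two, from an automorphism of a simple AH-algebra, and from twisted actions of all exact, non-amenable groups. We prove that this cannot happen for untwisted actions of commutative monoids by covering maps on compact spaces of any dimension.
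\end{abstract}
\maketitle

\section{Introduction}

Let \(X\) be a compact metrisable space, \(T\colon X\to X\) a covering map, and \(L\) a Hermitian line bundle over~\(X\). The sections of~\(L\) form a correspondence~\(\Hilm\) from \(\Cont(X)\) to itself by
\[
(f\xi g)(x)\defeq f(x)\xi(x)g(Tx),\qquad
\langle\xi,\eta\rangle(y)\defeq\sum_{Tx=y}\langle\xi(x),\eta(x)\rangle.
\]
If \(T\) is the shift on \(\{0,1\}^\N\) and \(L\) is trivial, then the Cuntz--Pimsner algebra~\(\CP_\Hilm\) is the Cuntz algebra~\(\CP_2\). It is \emph{purely infinite}: each non-zero hereditary subalgebra contains an infinite projection. If \(T\) is a minimal homeomorphism, then \(\CP_\Hilm\) is \emph{stably finite}: no matrix algebra over it contains an infinite projection.

A simple \(\Cst\)-algebra can only be covered by the classification theorems if it has one of these two properties. R\o rdam~\cite{Rordam} found a simple, nuclear \(\Cst\)-algebra that has neither. For \(\Cst\)-algebras that come from dynamical systems, however, there is a long line of positive results. Albandik and Meyer~\cite{AM} describe the Cuntz--Pimsner algebras of proper product systems over Ore monoids. When the product system comes from an action on a space, they find a groupoid model, and they determine its invariant measures and when it is locally contracting. In the simple case, an invariant measure implies stable finiteness, and local contractivity implies pure infiniteness. This leaves the question whether a simple Cuntz--Pimsner algebra over a commutative \(\Cst\)-algebra can fall between the two classes.

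We show that it can, already for the correspondences above. For each \(n\ge1\), we find a two-to-one covering map~\(T\) and a line bundle~\(L\) such that \(\CP_\Hilm\) is simple, \(\Mat_n(\CP_\Hilm)\) is finite, and some larger matrix algebra over~\(\CP_\Hilm\) is infinite (Theorem~\ref{the:N}). The fixed-point algebra of the gauge action is a simple AH-algebra. So a simple crossed product of a simple, stably finite \(\Cst\)-algebra by~\(\Z\) may contain both a finite and an infinite projection. The groupoid of~\(T\) is locally contracting, and the trivial line bundle over the same space gives a Kirchberg algebra. Thus pure infiniteness is not a property of the underlying dynamical system.

This example is a case of a general result (Theorem~\ref{the:main}). Let \(\Gr\) be \emph{any} minimal, effective, ample groupoid without a non-zero invariant Radon measure. We construct a minimal action of~\(\Gr\) on a space~\(X\), with a proper anchor map, and a twist over \(\Gr\ltimes X\) whose reduced \(\Cst\)-algebra is simple and neither stably finite nor purely infinite. If \(\Gr\) comes from an action of a group or an Ore monoid, then so does \(\Gr\ltimes X\). Hence we may prescribe the monoid. We get simple, unital, nuclear examples for every countable Ore monoid~\(P\) with exact group completion~\(G\), provided \(G\) is not amenable or there is a non-zero homomorphism \(P\to\N\) (Theorem~\ref{the:Ore}).

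In particular, every countable, exact, non-amenable group has a free, minimal, amenable action on a compact space with a twisted crossed product that is finite. So the conjecture that such actions have Kirchberg algebras as crossed products (see~\cite{GGKN,Gardella}) becomes false, for every group to which it applies, if twists are allowed. If we also allow locally compact spaces, then the dichotomy for simple twisted crossed products holds exactly for the supramenable groups (Theorem~\ref{the:supra}).

In the other direction, we prove the dichotomy for untwisted actions of commutative monoids by covering maps on compact spaces (Theorem~\ref{the:dichotomy}). Here a simple Cuntz--Pimsner algebra is purely infinite as soon as one of the maps is not injective. This needs no local contractivity and no bound on the dimension. It applies to topological higher-rank graphs with compact spaces of vertices and edges and surjective source maps.

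Finiteness in our examples comes from Chern classes, as in the work of Villadsen~\cite{Villadsen} and R\o rdam~\cite{Rordam}. The difficulty is that minimality works against this obstruction. We need independent line bundles at all points of an orbit, whereas minimality forces arbitrarily large pieces of the orbit to carry one and the same line bundle. We make this common line bundle a tensor product with one independent factor for each point of the piece. The factors are switched on one at a time, along nested shells around the piece, so that an arrow in a given compact set sees only boundedly many of them. We compare our results with earlier ones in Section~\ref{sec:previous}.

\section{Twisted actions of Ore monoids on spaces}
\label{sec:twisted}

All monoids are countable. All groupoids are second countable, locally compact, Hausdorff and \'etale. Such a groupoid~\(H\) is \emph{ample} if its object space~\(H^0\) is totally disconnected. It is effective if and only if the objects with trivial isotropy are dense, see \cite[Proposition~3.6]{Renault}. We write \(H_x\) for the set of arrows with source \(x\in H^0\).

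A \emph{twist} over~\(H\) is a Fell line bundle~\(L\), that is, a Hermitian line bundle over the arrow space with a continuous, associative, unitary multiplication \(L_g\otimes L_h\to L_{gh}\) and a compatible involution. The convolution algebra \(\Contc(H,L)\) has a maximal \(\Cst\)-completion \(\Cst(H,L)\) and a reduced one \(\Cred(H,L)\). Restriction to~\(H^0\) gives a faithful conditional expectation \(E\colon\Cred(H,L)\to\Cont_0(H^0)\). If \(H\) is amenable, then the two completions agree~\cite{SW}, are nuclear~\cite{Takeishi}, and satisfy the UCT~\cite{BL}.

We write \(\precsim\) for Cuntz subequivalence. The following lemma is well known.

\begin{lemma}
\label{lem:simple}
Let \(H\) be effective and let \(b\in\Cred(H,L)\) be positive and non-zero. There is a non-empty open subset \(V\subseteq H^0\) with \(f\precsim b\) for all positive \(f\in\Cont_0(V)\). If \(H\) is also minimal, then \(\Cred(H,L)\) is simple.
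\end{lemma}

\begin{proof}
Assume \(\norm{E(b)}=1\). Choose a self-adjoint \(b_0\in\Contc(H,L)\) with \(\norm{b-b_0}<1/4\) and an object~\(x\) with trivial isotropy and \(E(b)(x)>3/4\). The set \(\supp(b_0)\setminus H^0\) is compact. So \(x\) has an open neighbourhood~\(V\) on which \(E(b)>3/4\) and such that no arrow in this set has both source and range in~\(V\). For positive \(f\in\Cont_0(V)\), we get \(fb_0f=fE(b_0)f\) and hence \(fbf\ge fE(b)f-f^2/2\ge f^2/4\). This proves the first claim. It also shows that a non-zero ideal meets \(\Cont_0(H^0)\). The intersection corresponds to an invariant open subset, which is~\(H^0\) in the minimal case.
\end{proof}

Let \(P\) be a right Ore monoid as in \cite[Definition~3.7]{AM}, with group completion~\(G\). An \emph{action} of~\(P\) on a space~\(X\) \emph{by local homeomorphisms} is a family of local homeomorphisms \(T_p\colon X\to X\) with \(T_1=\mathrm{id}\) and \(T_{pq}=T_q\circ T_p\). Its groupoid~\(H\) is the union of the open subsets
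\[
H_{p,q}\defeq\{(x,pq^{-1},y)\in X\times G\times X\mid T_px=T_qy\},\qquad p,q\in P,
\]
see \cite[Definition~4.12]{AM}. Let \(L\) be a twist over~\(H\). We view its restriction to \(H_{p,1}\cong X\) as a line bundle~\(L^p\) over~\(X\). Let \(\Hilm_p\) be the closure of \(\Contc(H_{p,1},L)\) in \(\Cst(H,L)\). For compact~\(X\), this is the correspondence attached to \(T_p\) and~\(L^p\) in the introduction. The next result is due to Albandik and Meyer for trivial twists; see also~\cite{DKM} for \(P=\N\).

\begin{proposition}
\label{pro:model}
The spaces \(\Hilm_p\) form a proper product system over~\(P\) with unit fibre \(\Cont_0(X)\) and faithful left actions. Its Cuntz--Pimsner algebra is \(\Cst(H,L)\). If \(T_p\) is surjective, then \(\Hilm_p\) is full.
\end{proposition}

\begin{proof}
We have \(H_{p,1}^{-1}H_{p,1}=T_p(X)\subseteq H^0\), \(H_{p,1}H_{q,1}=H_{pq,1}\), and \(H_{p,1}H_{q,1}^{-1}=H_{p,q}\). Partitions of unity give the corresponding equations for linear spans of products of compactly supported sections. So \(\Hilm_p\) is a correspondence over \(\Cont_0(X)\) with a faithful left action, it is full if \(T_p\) is surjective, and the multiplication gives unitaries \(\Hilm_p\otimes\Hilm_q\to\Hilm_{pq}\). Furthermore, \(\Comp(\Hilm_q,\Hilm_p)\) is identified with the closed span of \(\Hilm_p\Hilm_q^*\), which is the closure of \(\Contc(H_{p,q},L)\). Since \(H^0\subseteq H_{p,p}\), the product system is proper.

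The maps \(\Comp(\Hilm_q,\Hilm_p)\to\Comp(\Hilm_{qt},\Hilm_{pt})\) are now inclusions. Their inductive limit over the pairs with \(pq^{-1}=g\) is the closure~\(\CP_g\) of the compactly supported sections of degree~\(g\). By \cite[Theorem~3.16]{AM}, the Cuntz--Pimsner algebra is the full section algebra of the Fell bundle \((\CP_g)_{g\in G}\). Representations of this Fell bundle and of \(\Cst(H,L)\) are both equivalent to \(^*\)-representations of \(\Contc(H,L)\).
\end{proof}

\begin{lemma}
\label{lem:extension}
Let \(\Gr\) be the groupoid of an action \((S_p)\) of~\(P\) on~\(Y\) by local homeomorphisms. Let \(\Gr\) act on~\(X\) with anchor map \(\pi\colon X\to Y\). Then \(\Gr\ltimes X\) is the groupoid of an action \((T_p)\) of~\(P\) on~\(X\) by local homeomorphisms, and \(\pi\) restricts to bijections \(T_p^{-1}(x)\to S_p^{-1}(\pi x)\).
\end{lemma}

\begin{proof}
Let \(T_px\defeq(\pi x,p,S_p\pi x)^{-1}\cdot x\). Locally, this is the action of a bisection. So it is a local homeomorphism. We have \(T_{pq}=T_q\circ T_p\), and the preimages of~\(x\) are the points \((y,p,\pi x)\cdot x\) with \(S_py=\pi x\). Furthermore, \(T_px=T_qx'\) holds if and only if \(S_p\pi x=S_q\pi x'\) and \(x=(\pi x,pq^{-1},\pi x')\cdot x'\). This gives compatible homeomorphisms \(H_{p,q}\cong\Gr_{p,q}\times_YX\).
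\end{proof}

\section{An obstruction to infinite projections}
\label{sec:obstruction}

Let a minimal, ample groupoid~\(\Gr\) with object space~\(Y\) act on~\(X\), with a proper, surjective anchor map~\(\pi\). We write the arrows of \(H\defeq\Gr\ltimes X\) as pairs \((\gamma,x)\) with source~\(x\) and range \(\gamma\cdot x\). Let \(L\) be a twist over~\(H\), and assume that \(B\defeq\Cred(H,L)\) is simple. Fix \(y_0\in Y\) and a compact open neighbourhood~\(K\) of~\(y_0\). Let \(e\in B\) be the characteristic function of \(\pi^{-1}(K)\).

\begin{lemma}
\label{lem:infinite}
If there is no non-zero \(\Gr\)-invariant Radon measure on~\(Y\), then some matrix algebra over~\(B\) contains an infinite projection.
\end{lemma}

\begin{proof}
Otherwise, \(eBe\) is simple, unital and stably finite. Then it has a normalised quasitrace~\(\tau\), see~\cite{BH}. This is linear on \(\Cont(\pi^{-1}K)\), so that it gives a probability measure on~\(\pi^{-1}K\). The equation \(\tau(v^*v)=\tau(vv^*)\) for sections~\(v\) supported in bisections says that this measure is invariant under the restriction of~\(H\) to \(\pi^{-1}K\). Its push-forward~\(\nu\) to~\(K\) is invariant under~\(\Gr|_K\). Since \(\Gr\) is minimal, \(Y\) is a disjoint union of compact open subsets that are moved into~\(K\) by bisections. Pulling~\(\nu\) back along these gives a non-zero invariant Radon measure on~\(Y\).
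\end{proof}

Let \(\iota\colon Z\to\pi^{-1}(y_0)\) be a continuous map from a compact space. Each \(\gamma\in\Gr_{y_0}\) gives a line bundle \(L(\gamma)\) over~\(Z\) with the fibres \(L_{(\gamma,\iota z)}\). The bundle \(L(y_0)\) is trivial.

\begin{lemma}
\label{lem:finite}
Let \(n\ge1\). Assume that \(\prod_{\gamma\in S}c_1(L(\gamma))^n\neq0\) in the cohomology of~\(Z\) for each finite, non-empty subset \(S\subseteq\Gr_{y_0}\setminus\{y_0\}\). Then all projections in \(\Mat_n(B)\) are finite.
\end{lemma}

\begin{proof}
In a simple \(\Cst\)-algebra, any projection is equivalent to a subprojection of any infinite projection, see~\cite[Section~1]{Cuntz}. So an infinite projection in \(\Mat_n(B)\) gives an \(n\times(n+1)\)-matrix~\(v\) over~\(B\) with \(v^*v=e\otimes1_{n+1}\). Approximate~\(v\) by a matrix~\(w\) over \(\Contc(H,L)\) with \(\norm{w^*w-e\otimes1_{n+1}}<1\). Apply~\(E\) and evaluate at \(\iota(z)\). This shows that the matrix
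\[
\biggl(\sum_{i=1}^n\sum_{\gamma\in\Gr_{y_0}}
\bigl\langle w_{ij}(\gamma,\iota z),w_{ik}(\gamma,\iota z)\bigr\rangle\biggr)_{1\le j,k\le n+1}
\]
is invertible for all \(z\in Z\). Since \(w\) has compact support, there is a finite, non-empty set \(S\subseteq\Gr_{y_0}\setminus\{y_0\}\) such that only \(\gamma\in S\cup\{y_0\}\) contribute. So the columns of~\(w\) give \(n+1\) sections of \(\bigoplus_{\gamma\in S\cup\{y_0\}}L(\gamma)^{\oplus n}\) that are linearly independent at each point. Their orthogonal complement has rank \(n\abs S-1\). Hence the Chern class \(c_{n\abs S}\) of the direct sum vanishes. But this class is \(\prod_{\gamma\in S}c_1(L(\gamma))^n\).
\end{proof}

\section{Twists over extensions of a minimal groupoid}
\label{sec:construction}

Throughout this section, \(\Gr\) is a minimal, effective, ample groupoid whose object space~\(Y\) has no isolated points, and \(n\ge1\). Fix \(y_0\in Y\) with trivial isotropy and let \(O\subseteq Y\) be its orbit. For \(a,b\in O\), there is a unique arrow from~\(b\) to~\(a\). We denote it by \((a,b)\). Fix compact open subsets \(C_1\subseteq C_2\subseteq\dotsb\) of~\(\Gr\) with \(C_l=C_l^{-1}\) and \(\bigcup C_l=\Gr\). If \(U\) is a bisection and \(y\in s(U)\), then \(Uy\) denotes the arrow in~\(U\) with source~\(y\).

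\subsection{Nested tiles}

We are going to construct finite subsets \(F_0\subseteq F_1\subseteq\dotsb\) of~\(O\), open neighbourhoods \(B_0\supseteq B_1\supseteq\dotsb\) of~\(y_0\), and open bisections \(U_{l,a}\) for \(a\in F_l\) with
\[
(a,y_0)\in U_{l,a},\qquad s(U_{l,a})=B_l,\qquad U_{l,y_0}=B_l.
\]
We start with \(F_0\defeq\{y_0\}\) and \(B_0\defeq Y\). For \(b\in B_l\cap O\), define
\[
\tau_{l,b}\colon F_l\to O,\qquad a\mapsto r(U_{l,a}b).
\]
We call \(\tau_{l,b}(F_l)\) the \emph{tile} of \emph{level}~\(l\) with \emph{base point}~\(b\). The tiles of level~\(0\) are the one-point subsets of~\(O\), and \(F_l\) is the tile of level~\(l\) with base point~\(y_0\).

\begin{lemma}
\label{lem:tiles}
We may choose this data so that the sets~\(B_l\) form a neighbourhood base at~\(y_0\) and the following holds for all \(l\ge1\):
\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} \(B_l\) is compact, and the sets \(r(U_{l,a})\) for \(a\in F_l\) are disjoint;
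\item\label{T2} \(C_l\cdot U_{l,a}\subseteq\bigcup_{a'\in F_l}U_{l,a'}\) for all \(a\in F_{l-1}\);
\item\label{T3} if \(k<l\) and \(c\in F_l\cap B_k\), then \(\tau_{k,c}(F_k)\subseteq F_l\), \(r(U_{l,c})\subseteq B_k\), and \(U_{l,\tau_{k,c}(a)}=U_{k,a}\cdot U_{l,c}\) for all \(a\in F_k\);
\item\label{T4} if \(k<l\) and \(b\in B_l\cap O\), then any tile of level~\(k\) that meets \(\tau_{l,b}(F_l)\) has the base point \(\tau_{l,b}(c)\) for some \(c\in F_l\cap B_k\);
\item\label{T5} \(F_l\cap B_{l-1}\) contains a point \(d_l\neq y_0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that the levels below~\(l\) have been constructed. Different tiles of the same level are disjoint by~\ref{T1}. Conditions \ref{T3} and~\ref{T4} imply that a tile is contained in each tile of higher level that it meets.

Choose \(d_l\in O\cap B_{l-1}\) different from~\(y_0\). Let \(Q\) be the finite set that consists of \(d_l\), the points of~\(F_{l-1}\), and the ranges of the arrows in~\(C_l\) with source in~\(F_{l-1}\). Let \(F_l\) be the union of the tiles of level less than~\(l\) that meet~\(Q\). This is finite. Since tiles are nested or disjoint, \(F_l\) contains each tile of level less than~\(l\) that it meets.

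Choose compact open bisections \(U_{l,a}\ni(a,y_0)\) for \(a\in F_l\) with a common source \(B_l=U_{l,y_0}\subseteq B_{l-1}\). We shrink~\(B_l\) finitely many times, restricting the bisections accordingly. First we arrange~\ref{T1} and that \(B_l\) has diameter less than~\(1/l\) in a fixed metric. For \(a\in F_{l-1}\), the set \(C_lU_{l,a}\setminus\bigcup_{a'}U_{l,a'}\) is compact and contains no arrow with source~\(y_0\). So we may arrange~\ref{T2}. The bisections \(U_{l,\tau_{k,c}(a)}\) and \(U_{k,a}U_{l,c}\) both contain the arrow \((\tau_{k,c}(a),y_0)\). So they agree over a neighbourhood of~\(y_0\), and we may arrange~\ref{T3}. Finally, the subset \(Y_k\defeq\bigcup_{a\in F_k}r(U_{k,a})\) is clopen. So we may arrange \(r(U_{l,a})\cap Y_k=\emptyset\) for \(k<l\) and \(a\in F_l\setminus Y_k\). Any other point of~\(F_l\) lies in a tile of level~\(k\) with base point in~\(F_l\). Now \ref{T4} follows from~\ref{T3}.
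\end{proof}

Condition~\ref{T3} for \(c=y_0\) says that \(U_{l,a}\) is a restriction of~\(U_{k,a}\) for \(a\in F_k\). So we may write \(\tau_b\) for~\(\tau_{l,b}\). Then
\begin{equation}
\label{eq:compose}
\tau_b\circ\tau_c=\tau_{\tau_b(c)}\quad\text{on }F_k
\qquad\text{for }k<l,\ b\in B_l\cap O,\ c\in F_l\cap B_k.
\end{equation}
We have \(\bigcup F_l=O\) by~\ref{T2}. Since \(d_l\notin F_{l-1}\), the sets~\(F_l\) increase strictly. Hence a tile determines its level and its base point. Let \(\Tiles\) be the countable set of all tiles.

The \emph{core} of a tile \(A=\tau_b(F_l)\) with \(l\ge1\) is the tile \(A^\circ\defeq\tau_b(F_{l-1})\). A tile of level~\(0\) is its own core. By \ref{T4} and~\eqref{eq:compose}, \(\tau_b\) maps the tiles in~\(F_l\) bijectively to the tiles in \(\tau_b(F_l)\), and it preserves cores. We say that a tile \emph{separates} \(a,b\in O\) if its core contains exactly one of these points.

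\begin{lemma}
\label{lem:separate}
If \(a\) and~\(b\) lie in a tile~\(A\), then all tiles that separate them are contained in~\(A\). If \((a,b)\in C_j\), then at most \(2j+1\) tiles separate \(a\) and~\(b\).
\end{lemma}

\begin{proof}
A tile that separates \(a\) and~\(b\) meets~\(A\). If its level were higher than that of~\(A\), then its core would contain~\(A\), which is impossible. So it is contained in~\(A\).

Let \((a,b)\in C_j\). At most two tiles of each level separate \(a\) and~\(b\). This gives at most \(2j\) tiles of level less than~\(j\). If there are others, let \(A\) be one of them with minimal level. Then \(a,b\in A\) by~\ref{T2}. So there is no further one by the first claim.
\end{proof}

\subsection{Freezing parameters}

We attach a parameter in \(M\defeq\C\mathrm P^n\) to each tile. To get a minimal system, some parameters must be fixed. Choose integers \(1\le l_1<m_1<l_2<m_2<\dotsb\) with \(m_j>l_j+\abs{F_{l_j}}\). Let
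\[
R_j\defeq r(U_{m_j,d_{m_j}})\subseteq B_{m_j-1}.
\]
This is a non-empty open subset of~\(Y\), and \(y_0\notin R_j\) by~\ref{T1}. Therefore,
\begin{equation}
\label{eq:away}
\tau_b(F_{m_j-1})\cap F_{m_j-1}=\emptyset\qquad\text{for all }b\in R_j\cap O.
\end{equation}
The tiles \(\tau_b(F_{l_j})\) with \(b\in R_j\cap O\) are called \emph{marked} tiles of \emph{type}~\(j\). A tile is \emph{frozen} if it is contained in a marked tile, and \emph{free} otherwise. Let \(\Free\) be the set of free tiles.

\begin{lemma}
\label{lem:matching}
There is an injective map \(\mu\colon O\setminus\{y_0\}\to\Free\) such that the core of~\(\mu(a)\) contains~\(a\), but not~\(y_0\).
\end{lemma}

\begin{proof}
If \(a\) lies in no marked tile, let \(\mu(a)\defeq\{a\}\). Any point lies in only finitely many marked tiles by~\eqref{eq:away}. So the maximal marked tiles partition the set of remaining points. Let \(A=\tau_b(F_{l_j})\) be a maximal marked tile. There are at least \(\abs A\) tiles of the form \(\tau_b(F_l)\) with \(l_j<l<m_j\). They are free because \(A\) is maximal. Their cores contain~\(A\), and they do not contain~\(y_0\) by~\eqref{eq:away}. Let \(\mu\) map~\(A\) injectively to these tiles. Each of them has positive level and determines \(j\) and~\(b\). So \(\mu\) is injective.
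\end{proof}

Choose a sequence \((w_j)_{j\ge1}\) in the compact metrisable space \(M^{\Free}\) such that each tail of it is dense. We define subsets \(M^\Tiles=Z_0\supseteq Z_1\supseteq\dotsb\) recursively. Choose \(z_j\in Z_{j-1}\) that agrees with~\(w_j\) on the free tiles, and let \(Z_j\) be the set of \(z\in Z_{j-1}\) with
\begin{equation}
\label{eq:freeze}
z(\tau_b(A))=z_j(A)\qquad\text{for all }b\in R_j\cap O\text{ and all tiles }A\subseteq F_{l_j}.
\end{equation}
The next lemma shows that this recursion never stops.

\begin{lemma}
\label{lem:consistent}
The conditions that define~\(Z_j\) prescribe a single value for each tile that is contained in a marked tile of type at most~\(j\), and nothing else. Restriction to the free tiles is a homeomorphism from \(Z\defeq\bigcap_jZ_j\) onto \(M^{\Free}\).
\end{lemma}

\begin{proof}
The marked tiles of type~\(j\) are disjoint. So we only have to compare~\eqref{eq:freeze} with the conditions of a type \(i<j\). Assume that \(\tau_{b'}(F_{l_i})\) meets \(\tau_b(F_{l_j})\), where \(b'\in R_i\cap O\) and \(b\in R_j\cap O\). Write \(b'=\tau_c(d_{m_i})\) with \(c\in B_{m_i}\cap O\). The tile \(\tau_c(F_{m_i})\) contains \(\tau_{b'}(F_{l_i})\), and \(m_i<l_j\). So \ref{T4} gives \(c=\tau_b(c')\) with \(c'\in F_{l_j}\cap B_{m_i}\). Let \(b''\defeq\tau_{c'}(d_{m_i})\in R_i\cap F_{l_j}\). Then \(b'=\tau_b(b'')\) and \(\tau_{b'}=\tau_b\circ\tau_{b''}\) on~\(F_{l_i}\) by~\eqref{eq:compose}. For a tile \(A\subseteq F_{l_i}\), the two values prescribed at \(\tau_{b'}(A)\) are \(z_i(A)\) and \(z_j(\tau_{b''}(A))\). They are equal because \(z_j\in Z_i\).
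\end{proof}

\subsection{The extension and its twist}

We need line bundles with a strictly associative tensor product. Let \(\Lambda\) be the set of lines \(\C u\subseteq\mathrm L^2[0,1]\) for measurable functions \(u\colon[0,1]\to\T\). This is an Abelian group under pointwise multiplication, with the invariant metric \(\dist(\C u,\C v)\defeq\min_{\lambda\in\T}\norm{u-\lambda v}_2\). Let \(\ell\) be the restriction to~\(\Lambda\) of the tautological line bundle over the projective space of \(\mathrm L^2[0,1]\). Pointwise multiplication and complex conjugation make~\(\ell\) a Fell line bundle over the topological group~\(\Lambda\).

View \(M\) as the projective space of the polynomials of degree at most~\(n\). The map
\[
\beta\colon M\to\Lambda,\qquad\C f\mapsto\C\cdot f/\abs f,
\]
is continuous by dominated convergence. The map \(f\mapsto\norm f_2\cdot f/\abs f\) is linear on each line. So \(\beta^*\ell\) is the tautological line bundle over~\(M\). Let \(\Lambda_j\subseteq\Lambda\) be the compact set of products of at most \(2j+1\) elements of \(\beta(M)\cup\beta(M)^{-1}\).

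For \(z\in M^\Tiles\) and \(a,b\in O\), let
\begin{equation}
\label{eq:cocycle}
\kappa_z(a,b)\defeq\prod_{A\in\Tiles}\beta(z(A))^{1_{A^\circ}(a)-1_{A^\circ}(b)}\in\Lambda.
\end{equation}
Only the tiles that separate \(a\) and~\(b\) contribute. By Lemma~\ref{lem:separate}, the product is finite, and it belongs to~\(\Lambda_j\) if \((a,b)\in C_j\). It depends continuously on~\(z\), and \(\kappa_z(a,b)\kappa_z(b,c)=\kappa_z(a,c)\).

We now take limits of these cocycles. Let \(\Omega\) be the set of pairs \((y,\varphi)\), where \(y\in Y\) and \(\varphi\colon\Gr_y\to\Lambda\) is a map with \(\varphi(y)=1\) and
\begin{equation}
\label{eq:bounded}
\varphi(\eta\gamma)\varphi(\gamma)^{-1}\in\Lambda_j
\qquad\text{for all }j\ge1,\ \gamma\in\Gr_y,\ \eta\in C_j\cap\Gr_{r(\gamma)}.
\end{equation}
Let \(\pi(y,\varphi)\defeq y\). For a compact open bisection~\(U\), let \(\operatorname{ev}_U(y,\varphi)\) be \(\varphi(Uy)\) if \(y\in s(U)\), and~\(1\) otherwise. Give~\(\Omega\) the coarsest topology for which \(\pi\) and all \(\operatorname{ev}_U\) are continuous.

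\begin{lemma}
\label{lem:Omega}
The space~\(\Omega\) is second countable, locally compact and Hausdorff, and \(\pi\) is proper. The groupoid~\(\Gr\) acts continuously on~\(\Omega\) by
\[
\gamma\cdot(s(\gamma),\varphi)\defeq\bigl(r(\gamma),\,\eta\mapsto\varphi(\eta\gamma)\varphi(\gamma)^{-1}\bigr).
\]
The map \(\kappa\colon\Gr\ltimes\Omega\to\Lambda\), \((\gamma,(y,\varphi))\mapsto\varphi(\gamma)\), is a continuous homomorphism.
\end{lemma}

\begin{proof}
There are countably many compact open bisections~\(U\), and each lies in some~\(C_{j(U)}\). So \(\Omega\) embeds into \(Y\times\prod_U\Lambda_{j(U)}\). The first claim follows if its image is closed. Let \((y_k,\varphi_k)\) be a sequence that converges in this product, and let \(y\defeq\lim y_k\). For \(\gamma\in\Gr_y\), choose \(U\ni\gamma\) and let \(\varphi(\gamma)\defeq\lim\varphi_k(Uy_k)\). This does not depend on~\(U\) because two choices agree over a neighbourhood of~\(y\). It satisfies~\eqref{eq:bounded} because \(C_j\) is open and \(\Lambda_j\) is closed. So the limit is the point \((y,\varphi)\) of~\(\Omega\).

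The formula for the action preserves~\eqref{eq:bounded}, and it makes~\(\kappa\) a homomorphism. The restriction of~\(\kappa\) to the arrows over~\(U\) is given by \(\operatorname{ev}_U\). So \(\kappa\) is continuous. For \(x\in\pi^{-1}(s(U))\), we have \(\operatorname{ev}_V(U\cdot x)=\operatorname{ev}_{VU}(x)\operatorname{ev}_U(x)^{-1}\) if \(\pi(x)\) lies in the clopen set \(s(VU)\), and \(\operatorname{ev}_V(U\cdot x)=1\) otherwise. So the action is continuous.
\end{proof}

For \(a\in O\) and \(z\in Z\), let
\[
\omega(a,z)\defeq\bigl(a,\,\gamma\mapsto\kappa_z(r(\gamma),a)\bigr)\in\Omega.
\]
Then \((b,a)\cdot\omega(a,z)=\omega(b,z)\). Let \(X\subseteq\Omega\) be the closure of \(\omega(O\times Z)\). This is an invariant subset. From now on, \(\pi\) denotes the map \(X\to Y\). It is proper with dense image, hence surjective. Let \(H\defeq\Gr\ltimes X\), with the twist \(L\defeq\kappa^*\ell\).

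\begin{proposition}
\label{pro:irreducible}
Any non-empty open subset \(V\subseteq X\) contains \(\pi^{-1}(R)\) for some non-empty open subset \(R\subseteq Y\).
\end{proposition}

\begin{proof}
The set~\(V\) contains a point \(\omega(a,z)\). After moving a neighbourhood of this point by a bisection, we may assume \(a=y_0\). The closed sets
\[
N_{l,\varepsilon}\defeq\bigl\{(y,\varphi)\in X\bigm| y\in B_l,\
\dist\bigl(\varphi(U_{l,a}y),\kappa_z(a,y_0)\bigr)\le\varepsilon\text{ for all }a\in F_l\bigr\}
\]
form a neighbourhood base at \(\omega(y_0,z)\). Indeed, for a compact open bisection~\(U\) and large~\(l\), either \(s(U)\cap B_l=\emptyset\) or \(U\) contains some~\(U_{l,a}\). Fix \(l\) and \(\varepsilon>0\) with \(N_{l,\varepsilon}\subseteq V\).

Let \(l_j\ge l\). By~\eqref{eq:away}, the frozen tiles in~\(F_l\) lie in marked tiles of type less than~\(j\). So \(z_j\) and~\(z\) agree on them. We may choose~\(j\) so that \(z_j\) is as close to~\(z\) as we like on the finitely many free tiles in~\(F_l\). Only tiles in~\(F_l\) separate points of~\(F_l\). Hence we may arrange
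\[
\dist\bigl(\kappa_{z_j}(a,y_0),\kappa_z(a,y_0)\bigr)\le\varepsilon\qquad\text{for all }a\in F_l.
\]

Now let \(b\in R_j\cap O\), \(z'\in Z\) and \(a\in F_l\). By Lemma~\ref{lem:separate}, the tiles that separate \(\tau_b(a)\) and \(b=\tau_b(y_0)\) lie in \(\tau_b(F_l)\). So they are the images under~\(\tau_b\) of the tiles that separate \(a\) and~\(y_0\). Thus \eqref{eq:freeze} gives \(\kappa_{z'}(\tau_b(a),b)=\kappa_{z_j}(a,y_0)\). Since \(R_j\subseteq B_l\), this shows \(\omega(b,z')\in N_{l,\varepsilon}\). The points \(\omega(b,z')\) of this form are dense in the open subset \(\pi^{-1}(R_j)\) of~\(X\). Hence \(\pi^{-1}(R_j)\subseteq N_{l,\varepsilon}\subseteq V\).
\end{proof}

\begin{proposition}
\label{pro:Chern}
The continuous map \(\iota\colon Z\to\pi^{-1}(y_0)\), \(z\mapsto\omega(y_0,z)\), satisfies the assumption on Chern classes in Lemma~\textup{\ref{lem:finite}}.
\end{proposition}

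\begin{proof}
Identify \(\Gr_{y_0}\) with~\(O\). The line bundle \(L(a)\) for \(a\in O\) is the pull-back of~\(\ell\) along \(z\mapsto\kappa_z(a,y_0)\). Let \(S\subseteq O\setminus\{y_0\}\) be finite and let \(\mu\) be as in Lemma~\ref{lem:matching}. By Lemma~\ref{lem:consistent}, we get a copy of \(M^{\mu(S)}\) in~\(Z\) by fixing the parameters of all other free tiles. Its cohomology ring is
\[
\Z[x_A\mid A\in\mu(S)]\bigm/(x_A^{n+1}),
\]
where \(x_A\) is the first Chern class of the tautological bundle over the factor~\(A\). The cores of the tiles in \(\mu(S)\) do not contain~\(y_0\). So \eqref{eq:cocycle} and the multiplication in~\(\ell\) show that \(c_1(L(a))\) restricts to the sum of those~\(x_A\) with \(a\in A^\circ\). For \(a\in S\), one summand is~\(x_{\mu(a)}\). When we expand \(\prod_{a\in S}c_1(L(a))^n\), all coefficients are non-negative, and \(\prod_{a\in S}x_{\mu(a)}^n\) occurs. This monomial is a generator of the top cohomology group because \(\mu\) is injective. So the product is not zero.
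\end{proof}

\begin{theorem}
\label{the:main}
Let \(\Gr\) be a minimal, effective, ample groupoid with no non-zero invariant Radon measure on its object space~\(Y\). Let \(n\ge1\). There are a second countable, locally compact \(\Gr\)-space~\(X\) and a twist~\(L\) over \(H\defeq\Gr\ltimes X\) with the following properties:
\begin{enumerate}
\item\label{M1} the anchor map \(\pi\colon X\to Y\) is proper and surjective, and each non-empty open subset of~\(X\) contains the preimage of a non-empty open subset of~\(Y\);
\item\label{M2} \(H\) is minimal and effective, and \(\Cred(H,L)\) is simple;
\item\label{M3} \(\Mat_n(\Cred(H,L))\) contains non-zero projections, and all of them are finite;
\item\label{M4} \(\Mat_m(\Cred(H,L))\) contains an infinite projection for some~\(m\);
\item\label{M5} if \(\Gr\) is amenable, principal or locally contracting, then so is~\(H\); and if \(\Cred(\Gr)\) is purely infinite, then so is the untwisted algebra \(\Cred(H)\).
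\end{enumerate}
In particular, \(\Cred(H,L)\) is neither stably finite nor purely infinite.
\end{theorem}

\begin{proof}
If \(Y\) had an isolated point, then it would be discrete by minimality, and the counting measure would be invariant. So the construction above applies. Proposition~\ref{pro:irreducible} gives~\ref{M1}. Each \(H\)-orbit is mapped onto a dense subset of~\(Y\). Hence it is dense by~\ref{M1}. The points over~\(O\) have trivial isotropy. So Lemma~\ref{lem:simple} gives~\ref{M2}. Proposition~\ref{pro:Chern} and Lemma~\ref{lem:finite} give~\ref{M3}, and Lemma~\ref{lem:infinite} gives~\ref{M4}.

Amenability and principality pass to transformation groupoids, see~\cite{AR}. Let \(\Gr\) be locally contracting. So each non-empty open subset of~\(Y\) contains an open subset~\(V\) with \(\overline V\subseteq s(U)\) and \(U\cdot\overline V\subsetneq V\) for some open bisection~\(U\). The preimages of \(V\) and~\(U\) have the same properties. Hence \(H\) is locally contracting by~\ref{M1}. Finally, \(\pi\) induces an embedding \(\Cred(\Gr)\subseteq\Cred(H)\). By Lemma~\ref{lem:simple} and~\ref{M1}, each non-zero positive element of \(\Cred(H)\) Cuntz dominates a non-zero projection in \(\Cont_0(Y)\). This projection is infinite if \(\Cred(\Gr)\) is purely infinite.
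\end{proof}

\section{Cuntz--Pimsner algebras that are finite, but not stably finite}
\label{sec:examples}

We begin with the monoid \((\N,+)\). Let \(\Gr_2\) be the groupoid of the shift~\(\sigma\) on \(\{0,1\}^\N\). It is minimal, effective, amenable and locally contracting, and \(\Cst(\Gr_2)=\CP_2\). It has no non-zero invariant measure.

\begin{theorem}
\label{the:N}
Let \(n\ge1\). There are a compact metrisable space~\(X\), a two-to-one covering map \(T\colon X\to X\), and a line bundle over~\(X\) such that the associated correspondence~\(\Hilm\) has the following properties:
\begin{enumerate}
\item \(\CP_\Hilm\) is simple, separable, unital and nuclear and satisfies the UCT;
\item \(\Mat_n(\CP_\Hilm)\) is finite, but \(\CP_\Hilm\) is not stably finite;
\item the fixed-point algebra of the gauge action is a simple, unital AH-algebra;
\item the groupoid of~\(T\) is locally contracting, and the Cuntz--Pimsner algebra for~\(T\) and the trivial line bundle is a Kirchberg algebra.
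\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem~\ref{the:main} to~\(\Gr_2\). Then \(X\) is compact. By Lemma~\ref{lem:extension}, \(H\) is the groupoid of a two-to-one covering map~\(T\). Since \(H\) is amenable, Proposition~\ref{pro:model} gives \(\CP_\Hilm=\Cst(H,L)=\Cred(H,L)\). This proves everything except~(3).

The fixed-point algebra is \(\varinjlim\Comp(\Hilm^{\otimes k})\). Here \(\Hilm^{\otimes k}\) is the module of sections of a vector bundle of rank~\(2^k\) over~\(X\). So the limit is a unital AH-algebra. It is also the reduced twisted \(\Cst\)-algebra of the subgroupoid of~\(H\) of degree~\(0\). This subgroupoid is principal. It is minimal by Theorem~\ref{the:main}.\ref{M1} because tail equivalence on \(\{0,1\}^\N\) is minimal. So Lemma~\ref{lem:simple} applies.
\end{proof}

\begin{corollary}
\label{cor:AH}
There are a simple, unital AH-algebra~\(D\) and an automorphism of \(D\otimes\Comp\) such that \((D\otimes\Comp)\rtimes\Z\) is simple and contains both a non-zero finite projection and an infinite projection.
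\end{corollary}

\begin{proof}
Let \(D\) be the fixed-point algebra in Theorem~\ref{the:N}. Since \(\Hilm\) is full, the spectral subspaces of the gauge action form a saturated Fell bundle over~\(\Z\). The Packer--Raeburn Stabilisation Trick gives \(\CP_\Hilm\otimes\Comp\cong(D\otimes\Comp)\rtimes\Z\), see \cite[Section~3]{AM}.
\end{proof}

\begin{theorem}
\label{the:Ore}
Let \(P\) be an Ore monoid with exact group completion~\(G\). Assume that \(G\) is not amenable or that there is a non-zero homomorphism \(\chi\colon P\to\N\). Let \(n\ge1\). Then there are an action of~\(P\) on a compact metrisable space~\(X\) by surjective local homeomorphisms, whose groupoid is minimal, principal and amenable, and a twist over this groupoid with the following properties. The Cuntz--Pimsner algebra~\(\CP\) of the resulting product system is simple, unital and nuclear and satisfies the UCT, \(\Mat_n(\CP)\) is finite, and \(\CP\) is not stably finite.
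\end{theorem}

\begin{proof}
The group~\(G\) is infinite. It has a free, minimal, amenable action on a Cantor set~\(Y'\): see~\cite{HM} if \(G\) is amenable, and \cite[Theorem~6.11]{RS} otherwise. If \(G\) is not amenable, then an amenable action has no invariant probability measure. In this case, we let \(P\) act on \(Y\defeq Y'\) by \(S_py\defeq p^{-1}y\). The groupoid of this action is \(\Gr=G\ltimes Y'\).

In the other case, let \(Y\defeq\{0,1\}^\N\times Y'\) and \(S_p(\xi,y)\defeq(\sigma^{\chi(p)}\xi,p^{-1}y)\). Extend \(\chi\) to \(G\to\Z\). Since \(\chi\) is unbounded on~\(P\), the groupoid~\(\Gr\) of this action consists of the pairs of arrows in \(\Gr_2\) and \(G\ltimes Y'\) of degrees \(\chi(g)\) and~\(g\) for \(g\in G\). So it is principal and minimal. It is amenable as a closed subgroupoid of \(\Gr_2\times(G\ltimes Y')\). It has no non-zero invariant measure because \(Y\) is a disjoint union of \(2^{\chi(p)}\) clopen subsets that \(S_p\) maps bijectively onto~\(Y\).

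In both cases, we apply Theorem~\ref{the:main}, Lemma~\ref{lem:extension} and Proposition~\ref{pro:model}.
\end{proof}

This covers \(\N^k\) for \(k\ge1\), the multiplicative monoid of positive integers, and all exact, non-amenable groups. For a group~\(G\), the product system is a saturated Fell bundle. So we also get an ordinary action of~\(G\) on \(\Cont(X)\otimes\Comp\), covering a free, minimal, amenable action on~\(X\), whose crossed product contains a non-zero finite projection and an infinite projection.

Amenable groups must be excluded in Theorem~\ref{the:Ore} because their actions on compact spaces have invariant measures. For locally compact spaces, the dividing line is different. A group is \emph{supramenable} if none of its non-empty subsets is paradoxical.

\begin{theorem}
\label{the:supra}
A countable group~\(G\) is supramenable if and only if every simple \(\Cst\)-algebra of the form \(\Cred(G\ltimes X,L)\), for a locally compact \(G\)-space~\(X\) and a twist~\(L\), is stably finite or purely infinite.
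\end{theorem}

\begin{proof}
We use two results of Kellerhals, Monod and R\o rdam \cite[Theorems 1.1 and~1.2]{KMR}. First, any cocompact action of a supramenable group on a locally compact space has a non-zero invariant Radon measure. If \(\Cred(G\ltimes X,L)\) is simple, then the action is minimal and hence cocompact. Composing the measure with~\(E\) gives a faithful, densely defined, lower semicontinuous trace. So the algebra is stably finite. Secondly, a countable group that is not supramenable has a free, minimal action on the non-compact Cantor set for which all compact open subsets are paradoxical. Theorem~\ref{the:main} applies to its transformation groupoid.
\end{proof}

\section{What happens without the twist?}
\label{sec:untwisted}

Now let \(P\) be a commutative monoid, written additively. We show that the examples above need line bundles~\(L^p\) of unbounded complexity.

\begin{theorem}
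\label{the:dichotomy}
Let \(P\) act on a compact metrisable space~\(X\) by surjective local homeomorphisms~\(T_p\), with a minimal and effective groupoid~\(H\). Let \(L\) be a twist over~\(H\). Assume that there is \(d\in\N\) such that each line bundle~\(L^p\) has \(d\) sections without common zero. If all \(T_p\) are injective, then \(\Cst(H,L)\) has a faithful tracial state. Otherwise, it is purely infinite and simple.
\end{theorem}

The assumption on~\(L\) holds if \(L\) is trivial or if \(X\) is finite-dimensional.

\begin{proof}
The groupoid~\(H\) is amenable by \cite[Theorem~6.3]{AM}. So \(B\defeq\Cst(H,L)\) is the reduced algebra. If all \(T_p\) are injective, then \(H\) comes from a minimal action of an Abelian group. This has an invariant probability measure, which gives a faithful tracial state.

Assume now that some \(T_t\) is not injective. For an open subset \(V\subseteq X\), let \([V]\) be the Cuntz class in~\(B\) of a positive function with open support~\(V\). We start with three observations.

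First, for \(p\in P\), there are \(e_p\in\N\) and \(\eta_1,\dotsc,\eta_{e_p}\in\Hilm_p\) with \(\sum\eta_i\eta_i^*=1\). If \(f\ge0\) has open support~\(V\), then \(f^2=\sum f\eta_i\eta_i^*f\), and the functions \(\eta_i^*f^2\eta_i\) vanish outside \(T_p(V)\). So
\begin{equation}
\label{eq:push}
[V]\le e_p\cdot[T_p(V)].
\end{equation}

Secondly, let \(U\subseteq X\) be open and non-empty. Finitely many sets of the form \(T_p^{-1}T_q(U)\) cover~\(X\). These sets grow if we add the same element to \(p\) and~\(q\). So we may use the same~\(p\) for all of them. Since \(T_p\) is surjective, we get
\begin{equation}
\label{eq:cover}
X=\bigcup_{h\in F}T_h(U)\qquad\text{for a finite subset }F\subseteq P.
\end{equation}
Apply this to the set of points with at least two preimages under~\(T_t\), and let \(m\defeq t+\sum_{h\in F}h\). Each point has two preimages under \(T_{t+h}\) for some \(h\in F\), and hence under~\(T_m\). So all fibres of~\(T_{km}\) have at least \(2^k\) points.

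Thirdly, there is \(D\in\N\) such that, for each \(k\ge1\), some continuous map \(g_k\colon X\to\R^D\) is injective on each fibre of~\(T_{km}\). For~\(g_1\), we take a partition of unity subordinate to a covering by \(D\) open sets on which \(T_m\) is injective. Assume that \(g_k\) has been found. The pairs of different points in the same fibre of~\(T_{km}\) form a compact set. So \(g_k\) separates them uniformly. Hence \(g_{k+1}\defeq g_k\circ T_m+\varepsilon g_1\) works for small \(\varepsilon>0\).

We claim that
\begin{equation}
\label{eq:bounded_comparison}
[X]\le dD\cdot[U]\qquad\text{for all non-empty open subsets }U\subseteq X.
\end{equation}
Choose \(F\) for~\(U\) as in~\eqref{eq:cover}. Let \(h_0\) be the sum of all elements of~\(F\). For \(h\in F\), let \(h'\) be the sum of the other elements, so that \(h+h'=h_0\). Let \(N\defeq\sum_{h\in F}e_{h'}\), let \(\Delta\) be the maximal size of a fibre of~\(T_{h_0}\), and let \(J\defeq d\Delta N^D\). Choose \(k\ge1\) with \(2^k\ge\abs F\cdot J\), and let \(p\defeq h_0+km\). The sets
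\[
V_h\defeq\{y\in X\mid\abs{T_h(U)\cap T_{km}^{-1}(y)}\ge J\},\qquad
W\defeq\{y\in X\mid\abs{U\cap T_p^{-1}(y)}\ge J\}
\]
are open. The sets \(V_h\) for \(h\in F\) cover~\(X\). Since \(T_p=T_{h'}T_{km}T_h\), we have \(T_{h'}(V_h)\subseteq W\). So \eqref{eq:push} gives \([X]\le\sum_h[V_h]\le N\cdot[W]\).

Let \(f_1,\dotsc,f_D\) be the coordinates of \(g_k\circ T_{h_0}\). This map takes each value at most \(\Delta\) times on a fibre of~\(T_p\). Let \(\zeta_1,\dotsc,\zeta_d\) be sections of~\(L^p\) without common zero, and let \(u\ge0\) have open support~\(U\). Define a \(dD\times N\)-matrix~\(\xi\) over~\(\Hilm_p\) by
\[
\xi_{(a,i),j}\defeq u\cdot f_i^{\,j}\cdot\zeta_a,\qquad 1\le a\le d,\quad 1\le i\le D,\quad 0\le j<N.
\]
Then \(\xi^*\xi\in\Mat_N(\Cont(X))\), and its value at~\(y\) is the Gram matrix of the restrictions of the columns of~\(\xi\) to \(T_p^{-1}(y)\). Let \(y\in W\). Some \(\zeta_a\) is non-zero at \(\Delta N^D\) points of \(U\cap T_p^{-1}(y)\). The map \(g_k\circ T_{h_0}\) takes at least \(N^D\) values at these points. So some \(f_i\) takes at least \(N\) values there. Vandermonde's determinant shows that the restricted columns are linearly independent. Thus \(\xi^*\xi\) is invertible at each point of~\(W\). Hence \(N\cdot[W]\le[\xi^*\xi]=[\xi\xi^*]\le dD\cdot[U]\). This proves~\eqref{eq:bounded_comparison}.

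Finally, let \(b\in B\) be positive and non-zero. Lemma~\ref{lem:simple} gives a non-empty open subset~\(V\) with \([V]\le[b]\). The space~\(X\) is infinite, and so it has no isolated points by minimality and compactness. Thus \(V\) contains \(dD\) different points of one orbit. Hence there are \(dD\) open bisections with a common non-empty source~\(U\) and disjoint ranges in~\(V\), over which \(L\) is trivial. Then \([1]\le dD\cdot[U]\le[V]\le[b]\). Since \(B\neq\C\), this says that \(B\) is purely infinite and simple.
\end{proof}

\begin{corollary}
\label{cor:graphs}
Let a commutative monoid act on a compact metrisable space by proper topological correspondences with surjective source maps, as in \textup{\cite[Section~4]{AM}}. If the Cuntz--Pimsner algebra is simple, then it is stably finite or purely infinite. It is purely infinite if and only if the action has no non-zero invariant measure.
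\end{corollary}

\begin{proof}
By \cite[Lemmas 4.9 and~4.10 and Theorem~4.17]{AM}, the algebra is \(\Cst(H)\) for the groupoid~\(H\) of an action by surjective local homeomorphisms on a compact metrisable space. Simplicity implies that \(H\) is minimal and effective, and the invariant measures for~\(H\) correspond to those for the original action, see \cite[Section~6]{AM}. Now apply Theorem~\ref{the:dichotomy}. There is an invariant measure in its first case. There is none in the second case because it would give a trace.
\end{proof}

\section{Comparison with earlier work}
\label{sec:previous}

R\o rdam's nuclear example in~\cite{Rordam} is a crossed product by~\(\Z\) of a non-simple \(\Cst\)-algebra, which is built from an endomorphism of infinite multiplicity of a multiplier algebra. Keuppens and Mart\'inez~\cite{KM} give a model for this example in the framework of twisted \'etale groupoids. So the existence of some twisted groupoid \(\Cst\)-algebra with a finite and an infinite projection is not new. What is new in Theorem~\ref{the:main} is that the groupoid may be prescribed up to an extension. This is what yields correspondences of finite rank, simple and stably finite coefficient algebras, and actions of a given group on a compact space. Corollary~\ref{cor:AH} shows that the regularity assumptions in pure infiniteness theorems such as the one for endomorphism crossed products in~\cite{Rordam95} cannot simply be dropped when passing to general crossed products by~\(\Z\).

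Three ideas in our construction have clear precedents. The use of Euler classes in Lemma~\ref{lem:finite} goes back to Villadsen~\cite{Villadsen}, and detecting them by a matching as in Proposition~\ref{pro:Chern} is due to R\o rdam~\cite{Rordam}. Giol and Kerr~\cite{GK} make a shift minimal by fixing a sparse set of coordinates. Nested families of tiles like those in Lemma~\ref{lem:tiles} appear for groups in the work of Gao, Jackson and Seward~\cite{GJS}. In~\cite{GK}, the fixed coordinates only need to have small density. This does not suffice without an invariant measure, where the obstruction in Lemma~\ref{lem:finite} tolerates no loss at all. The shells in Lemma~\ref{lem:matching} avoid this loss.

Kwa\'sniewski, Meyer and Prasad~\cite{KMP} prove the dichotomy for simple twisted \(\Cst\)-algebras of topologically free groupoids under a weak unperforation condition on a type semigroup. This semigroup uses only bisections over which the twist is trivial. Our examples show that their condition is not automatic for amenable groupoids. They also show that the criterion of Anantharaman-Delaroche~\cite{AD}, which is used in \cite[Section~6.5]{AM}, does not extend to twisted groupoids: local contractivity no longer implies pure infiniteness. For minimal, amenable groupoids with a Cantor set of objects, the dichotomy has recently been established by Elek and Tim\'ar~\cite{ET} and by Liu, Ma and Wu~\cite{LMW}. Theorem~\ref{the:main} takes the purely infinite groupoids in their theorems as input. Its output has an object space of infinite dimension, and it does not contradict the untwisted conjecture in~\cite{GGKN,Gardella}.

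Theorem~\ref{the:dichotomy} for \(P=\N\), a trivial twist and a finite-dimensional space is due to Carlsen and Thomsen~\cite{CT}; Geffen, Hua and Kranz~\cite{GHK} prove it through dynamical comparison. Our proof uses compactness to bound the constants \(D\) and~\(e_p\). We do not know whether Corollary~\ref{cor:graphs} remains true for actions of~\(\N^2\) on arbitrary locally compact spaces.

\begin{thebibliography}{99}

\bibitem{AM} S.~Albandik and R.~Meyer, \emph{Product systems over Ore monoids}, Doc. Math. \textbf{20} (2015), 1331--1402.

\bibitem{AD} C.~Anantharaman-Delaroche, \emph{Purely infinite \(C^*\)-algebras arising from dynamical systems}, Bull. Soc. Math. France \textbf{125} (1997), 199--225.

\bibitem{AR} C.~Anantharaman-Delaroche and J.~Renault, \emph{Amenable groupoids}, Monographies de L'Enseignement Math\'ematique, vol.~36, Geneva, 2000.

\bibitem{BL} S.~Barlak and X.~Li, \emph{Cartan subalgebras and the UCT problem}, Adv. Math. \textbf{316} (2017), 748--769.

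\bibitem{BH} B.~Blackadar and D.~Handelman, \emph{Dimension functions and traces on \(C^*\)-algebras}, J. Funct. Anal. \textbf{45} (1982), 297--340.

\bibitem{CT} T.~M. Carlsen and K.~Thomsen, \emph{The structure of the \(C^*\)-algebra of a locally injective surjection}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 1226--1248.

\bibitem{Cuntz} J.~Cuntz, \emph{\(K\)-theory for certain \(C^*\)-algebras}, Ann. of Math. (2) \textbf{113} (1981), 181--197.

\bibitem{DKM} V.~Deaconu, A.~Kumjian, and P.~Muhly, \emph{Cohomology of topological graphs and Cuntz--Pimsner algebras}, J. Operator Theory \textbf{46} (2001), 251--264.

\bibitem{ET} G.~Elek and \'A.~Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids} (2026), arXiv:2610.06713.

\bibitem{GJS} S.~Gao, S.~Jackson, and B.~Seward, \emph{Group colorings and Bernoulli subflows}, Mem. Amer. Math. Soc. \textbf{241} (2016).

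\bibitem{Gardella} E.~Gardella, \emph{Classifiability of crossed products} (2026), arXiv:2610.06586.

\bibitem{GGKN} E.~Gardella, S.~Geffen, J.~Kranz, and P.~Naryshkin, \emph{Classifiability of crossed products by nonamenable groups}, J. Reine Angew. Math. \textbf{797} (2023), 285--312.

\bibitem{GHK} S.~Geffen, S.~Hua, and J.~Kranz, \emph{Dynamical comparison for local homeomorphisms} (2026), arXiv:2608.13000.

\bibitem{GK} J.~Giol and D.~Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010), 107--119.

\bibitem{HM} G.~Hjorth and M.~Molberg, \emph{Free continuous actions on zero-dimensional spaces}, Topology Appl. \textbf{153} (2006), 1116--1131.

\bibitem{KMR} J.~Kellerhals, N.~Monod, and M.~R\o rdam, \emph{Non-supramenable groups acting on locally compact spaces}, Doc. Math. \textbf{18} (2013), 1597--1626.

\bibitem{KM} D.~Keuppens and D.~Mart\'inez, \emph{A groupoid model for R\o rdam's finite-infinite \(C^*\)-algebra} (2026), arXiv:2610.01543.

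\bibitem{KMP} B.~K. Kwa\'sniewski, R.~Meyer, and A.~Prasad, \emph{Type semigroups for twisted groupoids and a dichotomy for groupoid \(C^*\)-algebras} (2025), arXiv:2502.17190.

\bibitem{LMW} C.~Liu, X.~Ma, and J.~Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability} (2026), arXiv:2610.08511.

\bibitem{Renault} J.~Renault, \emph{Cartan subalgebras in \(C^*\)-algebras}, Irish Math. Soc. Bull. \textbf{61} (2008), 29--63.

\bibitem{Rordam95} M.~R\o rdam, \emph{Classification of certain infinite simple \(C^*\)-algebras}, J. Funct. Anal. \textbf{131} (1995), 415--458.

\bibitem{Rordam} M.~R\o rdam, \emph{A simple \(C^*\)-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003), 109--142.

\bibitem{RS} M.~R\o rdam and A.~Sierakowski, \emph{Purely infinite \(C^*\)-algebras arising from crossed products}, Ergodic Theory Dynam. Systems \textbf{32} (2012), 273--293.

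\bibitem{SW} A.~Sims and D.~P. Williams, \emph{Amenability for Fell bundles over groupoids}, Illinois J. Math. \textbf{57} (2013), 429--444.

\bibitem{Takeishi} T.~Takeishi, \emph{On nuclearity of \(C^*\)-algebras of Fell bundles over \'etale groupoids}, Publ. Res. Inst. Math. Sci. \textbf{50} (2014), 251--268.

\bibitem{Villadsen} J.~Villadsen, \emph{On the stable rank of simple \(C^*\)-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}
\end{document}
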